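\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\bS}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

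\title[Global existence and non-uniqueness for the dynamical $\Phi^4$ model]{Global existence and non-uniqueness for the dynamical $\Phi^4$ model in every dimension $d\geq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many global, probabilistically strong, analytically weak solutions of the dynamical $\Phi^4_d$ model with space-time white noise, for every $d\geq 2$ and every initial condition. The renormalized cube is defined by mollifying the solution in space, and its limit is required to exist and to be the same for every mollifier. The solutions differ from the solution of the linear equation by a continuous function, so the non-uniqueness is caused by the noise. We find the optimal regularity of this function. For $d=2$, a modulus of continuity $|\log r|^{-\gamma}$ implies uniqueness if $\gamma>1$ and does not if $\gamma<1$. For $d\geq3$, every H\"older exponent below $\min(d-2,2)$ is attained and no larger one is possible. There are also infinitely many mixing stationary solutions, which are non-Gaussian for $d\geq 4$. The proof is a convex integration scheme whose building blocks are made from the noise.
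\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dynamical $\Phi^4$ model describes the thermal fluctuations of the magnetization of a ferromagnet near its critical temperature. It is also the basic example in the stochastic quantization programme of Parisi and Wu \cite{PW81}. On the torus $\T^d$ it reads
\begin{equation}\label{eq:main}
\cL u=-u^3+\sqrt2\,\xi,\qquad \cL:=\partial_t+1-\Delta,
\end{equation}
where $\xi$ is a space-time white noise on a stochastic basis $(\Omega,\cF,(\cF_t)_{t\in\R},\mathbf P)$. The stationary solution $X$ of $\cL X=\sqrt2\xi$ has regularity just below $1-d/2$. For $d\geq2$ the cube therefore needs renormalization. The equation is subcritical in the sense of \cite{Hai14} for $d\leq3$, critical for $d=4$ and supercritical for $d\geq5$.

We study the weak formulation of \eqref{eq:main} which refers to the unknown alone. Let $u_\eps$ be a spatial mollification of $u$. An adapted process $u$ is a \emph{weak solution} if
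\begin{equation}\label{eq:weakintro}
u_\eps^3-C_\eps u_\eps\longrightarrow\sqrt2\,\xi-\cL u\qquad\text{as }\eps\to0,\text{ for every mollifier.}
\end{equation}
Here $C_\eps$ is the Wick constant, together with the usual logarithmic counterterm if $d=3$. See Definition~\ref{def:sol}.

We measure the regularity of $u-X$ in the following spaces. For $d\geq3$ let $\cX^\gamma=B^\gamma_{\infty,\infty}(\T^d)$ be the H\"older space. For $d=2$ let $\cX^\gamma$ be the space with norm
\[
\|w\|_{\cX^\gamma}=\|w\|_{L^\infty}+\sup_{x\neq y}|w(x)-w(y)|\log^\gamma\big(2+|x-y|^{-1}\big).
\]
The threshold exponents are
\[
\gamma_2=\gamma_3=1,\qquad \gamma_d=2\quad\text{for }d\geq4 .
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $0<\gamma<\gamma_d$. Let $u_0$ be an $\cF_0$-measurable distribution on $\T^d$, and let $u^{\rm lin}$ solve $\cL u^{\rm lin}=\sqrt2\xi$, $u^{\rm lin}(0)=u_0$. There are infinitely many weak solutions of \eqref{eq:main} on $(0,\infty)$, with pairwise distinct laws, such that $u(0)=u_0$ and $u-u^{\rm lin}\in C([0,\infty);\cX^\gamma)$ almost surely. Each $u(t)$ is a measurable function of $u_0$ and of the noise up to time $t$.
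\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $\gamma>\gamma_d$.
\begin{enumerate}
\item[(i)] Let $d=2$. Two weak solutions on $(0,\infty)$ with the same initial value coincide, provided both satisfy $u-X\in L^\infty_\loc([0,\infty);\cX^\gamma)$ almost surely.
\item[(ii)] Let $d\geq3$. There is no weak solution such that $u-X\in C(I;\cX^\gamma)$ almost surely for some open interval $I\neq\emptyset$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:stat}
Let $d\geq2$ and $0<\gamma<\gamma_d$. There are infinitely many weak solutions on $\R$ with $u-X\in C(\R;\cX^\gamma)$ which are stationary in space and time, mixing in time, and have pairwise distinct one-time laws. For $d\geq4$ none of them is a Gaussian process.
\end{corollary}

\subsection{Singular SPDEs}

The existing theory of \eqref{eq:main} depends on the dimension.
\begin{itemize}
\item For $d=2$, Da Prato and Debussche \cite{DD03} constructed a solution which is unique among those whose remainder $u-X$ has positive Besov regularity. It is global and uniquely ergodic \cite{TW18}. It is also a weak solution in our sense, by Lemma~\ref{lem:conv2}.
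\item For $d=3$, local solutions were obtained by Hairer \cite{Hai14}, and by Catellier and Chouk \cite{CC18} with the paracontrolled calculus of \cite{GIP15}. Mourrat and Weber \cite{MW17} proved that they are global. Uniqueness holds among distributions with a prescribed local expansion in terms of the noise.
\item For $d\geq4$ these theories do not apply, and $\wick{X^3}$ does not exist even as a space-time distribution. The scaling limits of the lattice measures are Gaussian \cite{Aiz82,Fro82,ADC21}. We know of no earlier construction of solutions to \eqref{eq:main} at fixed non-zero coupling.
\end{itemize}
Thus, for $d=2$, Theorems \ref{thm:main} and \ref{thm:sharp} determine how much regularity the Da Prato--Debussche uniqueness statement needs. For $d=3$ they show that the local expansion cannot be replaced by a regularity assumption on $u-X$. Our remainders have regularity $1-$, whereas that of the standard solution is $\frac12-$.

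\subsection{Convex integration}

Convex integration yields non-uniqueness for the Euler and Navier--Stokes equations \cite{DS09,BV19}. Hofmanov\'a, Zhu and Zhu \cite{HZZ23a} were the first to use it for a singular SPDE, the 3D Navier--Stokes system with space-time white noise. Later work treats the 2D system \cite{LZ23}, and the surface quasi-geostrophic equation in critical and supercritical regimes \cite{HZZ23b}. All these equations have a quadratic transport nonlinearity.

Whether the method gives non-uniqueness for the $\Phi^4$ model was posed as an open problem by Yamazaki \cite[Section 4]{Yam25}. Dong and Yamazaki \cite[Theorem 4.1]{DY26} then proved that, without noise, weak solutions are unique under minimal regularity. They concluded that a positive answer is highly unlikely, unless the white noise itself produces non-uniqueness. Theorem~\ref{thm:main} shows that it does.

For deterministic equations there are non-uniqueness results in spaces so rough that the nonlinearity exists only as a limit. This idea goes back to Christ \cite{Chr05}; see \cite{Pat26} for a recent instance. Here the remainder is continuous and its own cube is classical. The flexibility comes from its product with $\wick{X^2}$.

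\subsection{Decomposition}

We take the overall strategy from \cite{HZZ23a}. One subtracts the stochastic objects and splits what is left into an irregular part $v^1$ and a convex integration part $v^2$. Rough errors enter scale by scale, and one-sided mollification in time preserves adaptedness.

For $u=X+w$ the nonlinearity is formally $\wick{X^3}+3\wick{X^2}w+3Xw^2+w^3$. We correct errors with the second term, which is linear in $w$. For $d\geq3$, the part of $\wick{X^2}$ at frequency $N$ has size $N^{d-2}$. Hence there is a random field $Y$ of size $N^{2-d}$ with $3\E[\wick{X^2}Y]=1$. Adding $AY$ to $w$, with a slowly varying amplitude $A$, changes the nonlinearity by approximately $A$. All other changes are small as distributions. Two further points need attention.
\begin{itemize}
\item For $d=2$ a single scale gives no gain. We use $N$ consecutive scales at once and take a bounded function of their normalized sum. This gives a block of size $1/N$ in $L^\infty$.
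\item For $d\geq3$ the terms in \eqref{eq:weakintro} diverge, in a way that depends on the mollifier. They must be cancelled at the scale where they arise. On each dyadic shell we expand the symbol of the mollified cube in a Fourier series, and we provide one block for each of the leading coefficients. The part $v^1$ cancels $\wick{X^3}$. The part $v^2$ cancels the remaining divergences and the error in the equation.
\end{itemize}
The blocks for $d\geq 3$ are modelled on the term $w\prec\cL^{-1}\wick{X^2}$ of the paracontrolled ansatz \cite{GIP15,CC18}. That small oscillations can shift a renormalized product is also familiar from support theorems \cite{CF18,TW18,HS22}.

\subsection{Final remarks}

By \eqref{eq:weakintro}, $u_\eps$ solves the usual renormalized equation with mollified noise, up to an additional force which tends to zero as a distribution. We do not claim that our solutions are limits of that equation without the additional force. Nor do we claim reflection positivity, so there is no conflict with the triviality theorems. The endpoint $\gamma=\gamma_d$ is not decided here.

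\subsubsection*{Organization of the paper}
Section~\ref{s:pre} collects analytic tools, and Section~\ref{s:weak} introduces the stochastic objects and weak solutions. In Section~\ref{s:setup} we state the main iteration and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:stat}. The iteration is carried out in Section~\ref{s:two} for $d=2$ and in Section~\ref{s:high} for $d\geq3$. Theorem~\ref{thm:sharp} is proved in Section~\ref{s:sharp}. Appendix~\ref{s:app} contains the Wiener chaos estimates.

\section{Preliminaries}\label{s:pre}

\subsection{Function spaces}

We equip $\T^d=(\R/2\pi\Z)^d$ with the Haar probability measure and write $e_k(x)=e^{ik\cdot x}$ and $\la k\ra=(1+|k|^2)^{1/2}$. Spatial Fourier coefficients are denoted by $\hat F(k)$. The time domain $J$ is either $(0,\infty)$ or $\R$. Unless stated otherwise, $I'\Subset I\Subset J$ are bounded open intervals.

We write $\|F\|_{r,I}$ for the norm of $H^{-r}(I;H^{-r}(\T^d))$. Convergence in $H^{-r}_\loc$ means convergence in all these norms. A bounded spatial Fourier multiplier acts on these spaces with norm equal to the supremum of its symbol. Bounded pointwise convergence of symbols implies strong convergence of the operators.

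Throughout,
\[
s:=d+1,\qquad \tn{A}:=\sup_{t}\big(\|A(t)\|_{C^s}+\|\partial_tA(t)\|_{C^s}\big).
\]
We often use that $\|AF\|_{H^{-s}}\lesssim\|A\|_{C^s}\|F\|_{H^{-s}}$.

For $d=2$ we also need the spaces $H^{0,\alpha}$ with $\|F\|_{H^{0,\alpha}}^2=\sum_k\log^{2\alpha}(2+|k|)|\hat F(k)|^2$.

\begin{lemma}\label{lem:prod}
Let $d=2$ and $0<\alpha<\gamma$. The product of $F\in H^{0,-\alpha}$ and $w\in\cX^\gamma$ is defined by duality, and
$\|Fw\|_{H^{-1/4}}\lesssim\|F\|_{H^{0,-\alpha}}\|w\|_{\cX^\gamma}$.
\end{lemma}

\begin{proof}
Let $g=w\varphi$ with $\|w\|_{\cX^\gamma}=\|\varphi\|_{H^{1/4}}=1$. Then $\|g(\cdot+y)-g\|_{L^2}\lesssim\log^{-\gamma}(2+|y|^{-1})$. Averaging the square over $|y|\leq1/R$ gives $\sum_{|k|\geq R}|\hat g(k)|^2\lesssim\log^{-2\gamma}R$ for $R\geq2$. Summing over $R=e^{2^j}$ gives $\|g\|_{H^{0,\alpha}}\lesssim1$.
\end{proof}

\subsection{Smoothing and clipping}

Let $K>s$ be an integer, to be fixed in Section~\ref{s:setup}. Choose $\vartheta\in C_c^\infty((0,1))$ with integral one and vanishing moments of orders $1,\dots,K$. Let $\pi_M$ be the projection onto the spatial frequencies $|k|\leq M$. For $M\geq1$ and $L>0$ put
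\[
\cS_MF(t)=M\int\vartheta(M(t-t'))\,\pi_MF(t')\,dt',\qquad
\cC_{M,L}F=\cS_M\big(\mathbf 1_{J_M}\,[\cS_MF]_L\big).
\]
Here $[z]_L=\max(-L,\min(z,L))$ and $J_M=\{t:[t-2/M,t]\subset J\}$.

For a real distribution $F$ on $J\times\T^d$, the function $\cC_{M,L}F$ is smooth on $\R\times\T^d$ and vanishes outside $J$. Its value at time $t$ depends only on $F$ before time $t$. The clipping will give deterministic bounds on all amplitudes, and so replaces the stopping times of \cite{HZZ23a}.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item[(a)] For every $F$ we have $\tn{\cC_{M,L}F}\lesssim LM^{2s}$.
\item[(b)] Let $r\in\{s,K\}$, $M_j\to\infty$ and $M_j^{3r}\|F_j\|_{r,I}=o(L_j)$. Then $\cC_{M_j,L_j}F_j=\cS_{M_j}^2F_j$ on $I'$ for all large $j$.
\item[(c)] For large $M$ we have $\|F-\cS_M^2F\|_{K,I'}\lesssim M^{s-K}\|F\|_{s,I}$.
\item[(d)] If $F_j\to F$ in $H^{-K}_\loc$ and $M_j\to\infty$, then $\cS_{M_j}^2F_j\to F$ in $H^{-K}_\loc$.
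\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_M:L^2\to C^s$ has norm $O(M^{s+d/2})$, and a time derivative costs a factor $M$. This gives (a). On a compact subinterval of $I$ we have $|\cS_MF|\lesssim M^{2r+(d+1)/2}\|F\|_{r,I}$ for large $M$, which gives (b).

For (c) and (d), extend the distributions from $I$ to $\R$ and take the Fourier transform in time. The symbol of $1-\cS_M^2$ is bounded by a constant times $\min(1,|\omega|/M)^K+\mathbf 1_{|k|>M}$. Both claims follow.
\end{proof}

\section{Weak solutions}\label{s:weak}

\subsection{Stochastic objects}

Put $q_k=\la k\ra^{-2}$. The stationary linear solution is $X=\sum_kX_ke_k$, where $X_{-k}=\overline{X_k}$ and
\[
\E[X_k(t)X_l(t')]=\delta_{k,-l}\,q_k\,e^{-\la k\ra^2|t-t'|}.
\]
Almost surely $X\in C(\R;B^{1-d/2-\eta}_{\infty,\infty})$ for every $\eta>0$.

We also use the adapted time averages $X_k^\tau(t)=\tau^{-1}\int_{t-\tau}^tX_k(t')dt'$, which are $C^1$ in time. If $\tau\la k\ra^2\lesssim1$, then
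\begin{equation}\label{eq:avg}
q_k^\tau:=\E[X_k^\tau(t)X_{-k}(t)]\simeq q_k,\qquad \E|X^\tau_k|^2\simeq q_k,\qquad \E|\partial_tX_k^\tau|^2\lesssim\tau^{-2}q_k .
\end{equation}

We use three standard facts on Gaussian polynomials of bounded degree \cite{Jan97}. First, all their $L^p(\Omega)$ norms with $p<\infty$ are equivalent, also for Hilbert space valued polynomials (hypercontractivity). Second, convergence in probability implies convergence in $L^2(\Omega)$. Third, if $(U^1_k)_k,\dots,(U^m_k)_k$ are jointly Gaussian centred families, each of them orthogonal, then
\begin{equation}\label{eq:wick}
\E\Big|\sum c(k_1,\dots,k_m)\wick{U^1_{k_1}\cdots U^m_{k_m}}\Big|^2\leq m!\sum|c(k_1,\dots,k_m)|^2\prod_{i}\E|U^i_{k_i}|^2 .
\end{equation}

A \emph{mollifier} is a real function $\rho\in C_c^\infty(\R^d)$ with $\int\rho=1$. We write $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$ and $F_\eps=\rho_\eps*F$ for $\eps\in(0,1]$. Thus $\hat F_\eps(k)=\hat\rho(\eps k)\hat F(k)$.

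Let $d=2$ and $m\leq3$. The $k$-th Fourier coefficient of $\wick{X_\eps^m}$ converges in $L^2(\Omega)$, and its variance is $O(\la k\ra^{-2}\log^{m-1}(2+|k|))$ uniformly in $\eps$. Hence, for every bounded interval $I\subset\R$,
\begin{equation}\label{eq:wick2}
\wick{X_\eps^m}\to\wick{X^m}\quad\text{in }L^p(\Omega\times I;H^{0,-\alpha}),\qquad\alpha>m/2,\quad p<\infty .
\end{equation}
The limits do not depend on $\rho$.

\subsection{Notion of solution}

For $\kappa=(k_1,k_2)\in\Z^{2d}$, $k\in\Z^d$ and $\eps\in[0,1]$, the symbol of the mollified cube is
\[
m_{\eps,k}(\kappa)=\hat\rho(\eps k_1)\,\hat\rho(\eps k_2)\,\hat\rho(\eps(k-k_1-k_2)).
\]
Let
\[
\beta(\kappa)=\frac{2q_{k_1}q_{k_2}}{\la k_1\ra^2+\la k_2\ra^2+\la k_1+k_2\ra^2}\quad\text{if }d=3,\qquad\beta=0\quad\text{if }d\neq3,
\]
and define
\[
C_\eps=3\,\E X_\eps^2-9b_\eps,\qquad b_\eps=\sum_\kappa\beta(\kappa)m_{\eps,0}(\kappa).
\]
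For $d=3$ we have $b_\eps=\E[\wick{X_\eps^2}(\cL^{-1}\wick{X^2})_\eps]\simeq|\log\eps|$ as $\eps\to0$. This is the usual logarithmic counterterm, for the scheme in which the solution is mollified. A limit of the same form describes the renormalized cube of the $\Phi^4_3$ field in \cite{GH21}; we do not use this fact.

\begin{definition}\label{def:sol}
A weak solution of \eqref{eq:main} on $J$ is an adapted process $u$ with paths in $C(\overline J;\mathcal D'(\T^d))$ such that, for every mollifier and every $\varphi\in C_c^\infty(J\times\T^d)$,
\begin{equation}\label{eq:weak}
\lim_{\eps\to0}\la u_\eps^3-C_\eps u_\eps,\varphi\ra=\la\sqrt2\,\xi-\cL u,\varphi\ra\qquad\text{in probability.}
\end{equation}
\end{definition}

If $u=X+w$, then $\sqrt2\xi-\cL u=-\cL w$ and
\begin{equation}\label{eq:expand}
u_\eps^3-C_\eps u_\eps=\wick{X_\eps^3}+3\wick{X_\eps^2}w_\eps+3X_\eps w_\eps^2+w_\eps^3+9b_\eps u_\eps .
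\end{equation}

\begin{lemma}\label{lem:conv2}
Let $d=2$ and $w\in L^\infty(I;\cX^\gamma)$ almost surely. If $\gamma>1/2$, then $X_\eps w_\eps^2\to Xw^2$ in probability in $L^2(I;H^{-1/4})$. If $\gamma>1$, then also $\wick{X_\eps^2}w_\eps\to\wick{X^2}w$ in this sense.
\end{lemma}

\begin{proof}
By interpolation, $w_\eps\to w$ in $L^\infty(I;\cX^{\gamma'})$ for all $\gamma'<\gamma$. These spaces are algebras. Now apply Lemma~\ref{lem:prod} and \eqref{eq:wick2}.
\end{proof}

\section{Convex integration set-up and results}\label{s:setup}

Since the spaces $\cX^\gamma$ are nested, we may assume that $\gamma_d/2<\gamma<\gamma_d$. Fix $\eta>0$ and then $K$ such that
\begin{equation}\label{eq:par}
10s\eta<\min(\gamma_d-\gamma,1/4),\qquad \eta(K-s)\geq d+1 .
\end{equation}
Put $N_j=2^j$. The iteration starts at a level $j_0\geq2$, from an arbitrary adapted process $f$ with paths in $C(J;C^\infty(\T^d))$.

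At each level $j\geq j_0$ we will have an error $R_j$, which is a distribution on $J\times\T^d$. The total correction up to this level and the new correction are
\begin{equation}\label{eq:PD}
P_j=\cC_{j,N_j^\eta}R_j,\qquad D_j=P_j-P_{j-1},\qquad P_{j_0-1}=0 .
\end{equation}
Whatever the errors are, Lemma~\ref{lem:smooth}(a) gives the deterministic bound
\begin{equation}\label{eq:D}
\tn{D_j}\lesssim N_j^{2\eta}.
\end{equation}

\begin{proposition}\label{p:it}
There are an adapted process $v$ and errors $(R_j)_{j\geq j_0}$ such that the following holds, with $w=f+v$ and $u=X+w$.
\begin{enumerate}
\item[(i)] We have $v\in C(\R;\cX^\gamma)$ and $v=0$ outside $J$. With a constant independent of $f$ and $j_0$,
\[
\sup_{t\in\R}\E\|v\|^2_{C([t,t+1];\cX^\gamma)}\lesssim N_{j_0}^{-2\eta}.
\]
For $\varphi\in C^\infty(\T^d)$, the process $\la v(\cdot),\varphi\ra$ has zero quadratic variation.
\item[(ii)] The value $v(t)$ is a measurable function of $(X,f)$ up to time $t$. If $J=\R$, the map $(X,f)\mapsto v$ commutes with space-time translations.
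\item[(iii)] Almost surely, $R_j$ converges in $H^{-K}_\loc$ to a limit $R$.
\item[(iv)] For every mollifier there are deterministic spatial Fourier multipliers $r_j(\eps)$ with
\begin{equation}\label{eq:r}
\|r_j(\eps)\|\lesssim_\eps N_j^{-1},\qquad\sup_\eps\sum_j\|r_j(\eps)-r_{j+1}(\eps)\|<\infty,\qquad\lim_{\eps\to0}r_j(\eps)=\mathrm{Id}\ \text{ strongly},
\end{equation}
such that, in probability in $H^{-K}_\loc$ as $\eps\to0$,
\[
\cL w+u_\eps^3-C_\eps u_\eps-\sum_{j\geq j_0}r_j(\eps)D_j\longrightarrow-R .
\]
\end{enumerate}
\end{proposition}

Quadratic variation is understood as a limit in probability along deterministic partitions. Its vanishing means that $v$ carries no hidden martingale part. The proposition is proved in Sections \ref{s:two} and \ref{s:high}. It implies that every smooth remainder can be approximated by remainders of solutions.

\begin{theorem}\label{thm:h}
For every $f$ and $j_0$ as above, $u=X+f+v$ satisfies \eqref{eq:weak} on $J$.
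\end{theorem}

\begin{proof}
By (iii), $j^{3K}\|R_j\|_{K,I}=o(N_j^\eta)$ almost surely for every $I$. Lemma~\ref{lem:smooth}(b) and (d) then give $P_j\to R$ in $H^{-K}_\loc$. Summation by parts yields
\[
\sum_{j\geq j_0}r_j(\eps)D_j=r_{j_0}(\eps)R+\sum_{j\geq j_0}\big(r_j(\eps)-r_{j+1}(\eps)\big)(P_j-R).
\]
By \eqref{eq:r}, each term of the last series tends to zero with $\eps$, and the tails of the series are small uniformly in $\eps$. Hence the left hand side tends to $R$. By (iv), $u_\eps^3-C_\eps u_\eps\to-\cL w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $j_0$ so that the expectation in Proposition~\ref{p:it}(i) is at most one. For $\ell\in\mathbb N$ apply Theorem~\ref{thm:h} with $J=(0,\infty)$ and
\[
f(t)=e^{t(\Delta-1)}(u_0-X(0))+3\ell t .
\]
Then $u=u^{\rm lin}+3\ell t+v$ is a weak solution with $u(0)=u_0$. The random variable
\[
\int u(1)\,dx-e^{-1}\int u(0)\,dx=X_0(1)-e^{-1}X_0(0)+3\ell+\int v(1)\,dx
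\]
has expectation in $[3\ell-1,3\ell+1]$. So different values of $\ell$ give different laws.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stat}]
Take $J=\R$, $f\equiv3\ell$ and $j_0$ as before. By Proposition~\ref{p:it}(ii), $u$ is a translation equivariant function of $X$. It is therefore stationary and mixing. Moreover $\E\int u(t)dx\in[3\ell-1,3\ell+1]$.

Let $d\geq4$ and suppose that $u$ is Gaussian. Take $\varphi=\zeta(t)$ in \eqref{eq:weak}, with $\int\zeta\neq0$. The convergence then holds in $L^2(\Omega)$, so the components in the third chaos of $u$ stay bounded. Let $\nu_u$ be the spectral measure of $u$ on $\R\times\Z^d$. Fatou's lemma gives
\begin{equation}\label{eq:gauss}
\int|\hat\zeta(\omega_1+\omega_2+\omega_3)|^2\,\mathbf 1_{k_1+k_2+k_3=0}\,d\nu_u^{\otimes3}<\infty .
\end{equation}
Let $B$ be a negative set of $\nu_u-\nu_X/4$, so that $\nu_u\leq\nu_X/4$ on $B$ and $\nu_u\geq\nu_X/4$ off $B$. On bounded Borel sets we have $\nu_X^{1/2}\leq\nu_u^{1/2}+\nu_v^{1/2}$. Hence $\nu_X(B)\leq4\Var v(0,0)<\infty$.

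On the set $\{|\omega|\leq N^2,\ N\leq|k|<2N\}$, the density of $\nu_X$ is comparable to $N^{-4}$. This set has volume comparable to $N^{d+2}$, of which $B$ occupies only $O(N^4)$. For large dyadic $N$, the triples in this set which avoid $B$ therefore contribute at least $cN^{2(d+2)-12}\geq c$ to \eqref{eq:gauss}. This is a contradiction.
\end{proof}

\begin{remark}
The non-uniqueness does not come from a singularity at the initial time. Take $J=\R$ and a smooth $f$ which vanishes for $t\leq0$. By Proposition~\ref{p:it}(ii), the resulting solution agrees up to time $0$ with the stationary solution for $f=0$. By (i), it differs from it later if $f$ becomes large.
\end{remark}

\section{The main iteration for $d=2$ -- proof of Proposition \ref{p:it}}\label{s:two}

\subsection{Building blocks}

Let $\mathbb B_j=\{k\in\Z^2:e^{N_j}\leq|k|<e^{2N_j}\}$ and $\tau_j=e^{-4N_j}$. The bands $\mathbb B_j$ are consecutive. By \eqref{eq:avg},
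\[
V_j:=\sum_{k\in\mathbb B_j}\E|X_k^{\tau_j}|^2\simeq N_j,\qquad Q_j:=\sum_{k\in\mathbb B_j}q_k^{\tau_j}\simeq N_j .
\]
Define a Gaussian field of unit variance, and the building block, by
\[
G_j=V_j^{-1/2}\sum_{k\in\mathbb B_j}X_k^{\tau_j}e_k,\qquad Y_j=\frac{V_j}{3Q_j^2}\big(1-e^{1/2}\cos G_j\big).
\]
Then $|Y_j|\lesssim N_j^{-1}$. For centred jointly Gaussian $U,G$ we have $\E[\wick{U^2}\Phi(G)]=\E[UG]^2\,\E\Phi''(G)$. Therefore
\[
g_{j,\eps}(y):=3\,\E\big[\wick{X_\eps^2}(t,x)\,Y_j(t,x-y)\big]=\Big(Q_j^{-1}\sum_{k\in\mathbb B_j}q_k^{\tau_j}\hat\rho(\eps k)e^{ik\cdot y}\Big)^2 .
\]

\begin{lemma}\label{lem:fl2}
Let $\Pi_{j,\eps,y}=3\wick{X_\eps^2}\,Y_j(\cdot-y)-g_{j,\eps}(y)$. Then $\E\|\Pi_{j,\eps,y}(t)\|_{H^{-s}}^2\lesssim N_j^{-1}$, uniformly in $t$, $y$ and $\eps\in[0,1]$.
\end{lemma}

\begin{proof}
It suffices to bound the variance of each Fourier coefficient by $CN_j^{-1}$. Write $X_\eps=U+U'$, where $U$ contains the frequencies in $\mathbb B_j$. Then $U'$ is independent of $(U,Y_j)$, and $\wick{X_\eps^2}=\wick{U'^2}+2U'U+\wick{U^2}$.

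The Fourier coefficients of $U'$ are orthogonal and have bounded variances. The same holds for $\wick{U'^2}$, because $\sum_kq_k^2<\infty$. Conditioning on $(U,Y_j)$, we see that the first two terms contribute at most a constant times
\[
\E\|Y_j\|_{L^2}^2+\E\|UY_j(\cdot-y)\|_{L^2}^2\lesssim N_j^{-1}.
\]

The last term is $3\wick{U^2}Y_j(\cdot-y)=\Phi(\mathbf G)$, where $\mathbf G=(V_j^{-1/2}U,\,G_j(\cdot-y))$ and $|\nabla\Phi(z)|\lesssim1+|z|^2$. The Gaussian field $\mathbf G(t,\cdot)$ has bounded pointwise variance. Its covariance operator on $L^2(\T^2;\R^2)$ has norm $O(\max_{\mathbb B_j}q_k)=O(e^{-2N_j})$. By the Gaussian Poincar\'e inequality, each Fourier coefficient of $\Phi(\mathbf G)$ has variance $O(e^{-2N_j})$.
\end{proof}

\subsection{Construction of $v$ and of the errors}

Suppose that $D_i$ is known for $j_0\leq i<j$. Put $w_j=f+\sum_{j_0\leq i<j}D_iY_i$ and
\[
R_j=-\cL w_j-\wick{X^3}-3\wick{X^2}f-3Xw_j^2-w_j^3-\sum_{j_0\leq i<j}D_i\Pi_{i,0,0}.
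\]
Then \eqref{eq:PD} defines $D_j$. Finally let $v_j=D_jY_j$ and $v=\sum_{j\geq j_0}v_j$. Property (ii) is clear from the construction.

\subsection{Verification of (i)}

For $r>0$ and $L\geq0$ we have $\min(1,Lr)\log^\gamma(2+1/r)\lesssim\log^\gamma(2+L)$. With \eqref{eq:D} this gives
\[
\|v_j(t)\|_{\cX^\gamma}\lesssim N_j^{-1+2\eta}\log^\gamma\big(2+\|\nabla G_j(t)\|_{L^\infty}\big).
\]
Summing absolute values of Fourier coefficients shows that the supremum of $|\nabla G_j|$ over $[t,t+1]\times\T^2$ has second moment $O(e^{CN_j})$. So the norm of $v_j$ in $L^2(\Omega;C([t,t+1];\cX^\gamma))$ is $O(N_j^{\gamma-1+2\eta})=O(N_j^{-\eta})$. This proves the moment bound, and the almost sure convergence of the series.

We turn to the quadratic variation. Let $\varrho_h(x)=\E[G_j(t+h,x)G_j(t,0)]$. The covariance of $Y_j$ is a constant of size $N_j^{-2}$ times $\cosh\varrho_h-1$. We have $\sum_k|\hat\varrho_h(k)|\leq1$. We also have $|\hat\varrho_0(k)-\hat\varrho_h(k)|\lesssim|h|$, because $\E|X_k(t+h)-X_k(t)|^2\leq2|h|$. Expanding the hyperbolic cosine, we find that all Fourier coefficients of $\cosh\varrho_0-\cosh\varrho_h$ are $O(|h|)$. Together with \eqref{eq:D},
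\[
\big\|\la v_j(t+h)-v_j(t),\varphi\ra\big\|_{L^2(\Omega)}\lesssim_\varphi N_j^{-1+2\eta}|h|^{1/2},\qquad|h|\leq1 .
\]
Hence the tails of $\sum_jv_j$ have small expected sums of squared increments, uniformly over partitions of a bounded interval. Finite sums of the $v_j$ are $C^1$ in time. So $\la v,\varphi\ra$ has zero quadratic variation.

\subsection{Verification of (iii) and (iv)}

Let $r_j(\eps)$ be the convolution with $\rho_\eps g_{j,\eps}$. Then
\[
3\wick{X_\eps^2}(v_j)_\eps=r_j(\eps)D_j+E_j(\eps),\qquad E_j(\eps):=\int\rho_\eps(y)D_j(\cdot-y)\Pi_{j,\eps,y}\,dy .
\]
Put $E_j(0)=D_j\Pi_{j,0,0}$. By Lemma~\ref{lem:fl2} and \eqref{eq:D}, the norm of $E_j(\eps)$ in $L^2(\Omega\times I;H^{-s})$ is $O(N_j^{-1/2+2\eta})$, uniformly in $\eps\in[0,1]$. In particular $\sum_jE_j(0)$ converges almost surely. Using also Lemma~\ref{lem:prod} and $\gamma>1/2$, we obtain (iii) with
\[
R=-\cL w-\wick{X^3}-3\wick{X^2}f-3Xw^2-w^3-\sum_jE_j(0).
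\]

For fixed $j$ we have $r_j(\eps)\to\mathrm{Id}$ strongly, and $v_j$ is smooth in space. So $E_j(\eps)\to E_j(0)$ in probability by Lemma~\ref{lem:conv2}. By the uniform bound, the sums over $j$ converge as well. The limit in (iv) now follows from \eqref{eq:expand}, \eqref{eq:wick2} and Lemma~\ref{lem:conv2}.

It remains to check the first two properties in \eqref{eq:r}. For $y$ in the support of $\rho_\eps$,
\[
\sum_{k\neq0}q_k\big|\hat\rho(\eps k)e^{ik\cdot y}-\mathbf 1_{|k|\leq1/\eps}\big|\lesssim\sum_{k\neq0}q_k\min\big(\eps|k|,(\eps|k|)^{-1}\big)\lesssim1 .
\]
Hence, for these $y$,
\[
g_{j,\eps}(y)=\theta_j(\eps)^2+O(N_j^{-1}),\qquad\theta_j(\eps):=Q_j^{-1}\sum_{k\in\mathbb B_j,\,|k|\leq1/\eps}q_k^{\tau_j}.
\]
The numbers $\theta_j(\eps)\in[0,1]$ are non-increasing in $j$ and vanish for large $j$. This proves \eqref{eq:r}. \qed

\section{The main iteration for $d\geq3$ -- proof of Proposition \ref{p:it}}\label{s:high}

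In this section
\[
M_j=N_j^\eta,\qquad\sigma=\frac{d-2}2,\qquad a=\frac{(d-4)_+}2,\qquad\nu=d-2-a .
\]
Treating $d=3$ and $d\geq 4$ separately, one checks that
\begin{equation}\label{eq:exp}
\sigma-a=\gamma_d/2,\qquad\nu\geq\gamma_d,\qquad\nu-\sigma\geq1/2 .
\end{equation}
In pathwise estimates the implicit constants may depend on the sample point, on $f$ and on the time interval. They never depend on the indices $i,j,n$ or on $\eps$. The bounds on amplitudes have deterministic constants which do not depend on $f$.

\subsection{Expansion of the mollifier}

We partition $\Z^{2d}$ into the shells $\bS_0=\{|\kappa|_\infty<2\}$ and $\bS_j=\{N_j\leq|\kappa|_\infty<2N_j\}$, $j\geq1$. Let $\chi:\R^{2d}\to[0,1]$ be smooth and even, supported in $\{1/2<|\kappa|_\infty<3\}$, and equal to one on $\{1\leq|\kappa|_\infty\leq2\}$. Put $\chi_0=\mathbf 1_{\bS_0}$ and $\chi_j=\chi(\cdot/N_j)$ for $j\geq1$. Let
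\[
\Gamma_j=\Z^{2d}\cap[-4N_j,4N_j)^{2d},\qquad\Lambda_j=\{n\in\Gamma_j:|n|\leq M_j\},\qquad\psi_{j,n}(\kappa)=e^{2\pi i\,n\cdot\kappa/(8N_j)},
\]
and, for $n\in\Gamma_j$,
\[
\mu_{j,n}(\eps,k)=(8N_j)^{-2d}\sum_\kappa\chi_j(\kappa)\,m_{\eps,k}(\kappa)\,\overline{\psi_{j,n}(\kappa)} .
\]
Fourier inversion on $(\Z/8N_j\Z)^{2d}$ gives the exact formula
\begin{equation}\label{eq:inv}
m_{\eps,k}(\kappa)=\sum_{n\in\Gamma_j}\mu_{j,n}(\eps,k)\psi_{j,n}(\kappa),\qquad\kappa\in\bS_j .
\end{equation}
For $j\geq1$, one of $|k_1|,|k_2|$ is at least $N_j/2$ on the support of $\chi_j$. So the derivatives of order $l$ of $\chi_jm_{\eps,k}$ are $O(N_j^{-l}\la\eps N_j\ra^{-p})$ for every $p$, uniformly in $k$. Summation by parts gives
\begin{equation}\label{eq:mu}
|\mu_{j,n}(\eps,k)|\lesssim_{p,\rho}\la n\ra^{-p}\la\eps N_j\ra^{-p}\qquad\text{for every }p .
\end{equation}
For $j=0$ this bound is trivial. We write $\mu_{j,n}(\eps)$ for the spatial multiplier with symbol $\mu_{j,n}(\eps,\cdot)$. As $\eps\to0$ it converges strongly to $\mu_{j,n}(0)$, which is a real number independent of $\rho$.

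Put $\lambda_j=\mu_{j,0}(0)\simeq1$ and $r_j(\eps)=\lambda_j^{-1}\mu_{j,0}(\eps)$. The symbol of $r_j(\eps)$ is an average of $m_{\eps,k}$ over $|\kappa|\simeq N_j$. It equals $\hat\rho(\eps k)+O(\eps N_j)$, and it is also $O((\eps N_j)^{-1})$. Hence \eqref{eq:r} holds.

\subsection{Building blocks}

Corresponding to \eqref{eq:inv}, we define
\begin{align*}
T_{j,n}&=\sum_{\kappa\in\bS_j,\,k_3\in\Z^d}\psi_{j,n}(\kappa)\wick{X_{k_1}X_{k_2}X_{k_3}}\,e_{k_1+k_2+k_3},&
W_{j,n}&=\sum_{\kappa\in\bS_j}\psi_{j,n}(\kappa)\wick{X_{k_1}X_{k_2}}\,e_{k_1+k_2},\\
B_{j,n}(w,w')&=\sum_{\kappa\in\bS_j}\psi_{j,n}(\kappa)\,\hat w(k_1)\hat w'(k_2)\,e_{k_1+k_2},&
\beta_{j,n}&=\sum_{\kappa\in\bS_j}\psi_{j,n}(\kappa)\beta(\kappa).
\end{align*}
Note that $|\beta_{j,n}|\leq\sum_{\bS_j}\beta\lesssim1$.

For $|k|_\infty\leq3N_j$ let $Z^j_k=X^\tau_{-k}/q^\tau_k$ with $\tau=N_j^{-2}$. By \eqref{eq:avg},
\begin{equation}\label{eq:Z}
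\E[Z^j_k(t)X_l(t)]=\delta_{k,l},\qquad\E|Z_k^j|^2\lesssim\la k\ra^2,\qquad\E|\partial_tZ^j_k|^2\lesssim N_j^4\la k\ra^2 .
\end{equation}
The building blocks are
\[
Y_{j,n}=\frac1{6\,(8N_j)^{2d}}\sum_\kappa\chi_j(\kappa)\overline{\psi_{j,n}(\kappa)}\,\wick{Z^j_{k_1}Z^j_{k_2}}\,e_{-k_1-k_2}.
\]
All these objects are real, by the symmetry $\kappa\mapsto-\kappa$. The equal-time expectations $\E[W_{j,n}Y_{i,n'}]$ are constants, and they vanish unless $|i-j|\leq2$.

The blocks are designed so that
\begin{equation}\label{eq:dual}
3\sum_{j\geq0}\sum_{n\in\Gamma_j}\mu_{j,n}(\eps,k)\,\E[W_{j,n}Y_{i,n'}]=\mu_{i,n'}(\eps,k).
\end{equation}
Indeed, by \eqref{eq:inv} the left hand side is $3\sum_\kappa m_{\eps,k}(\kappa)\E[\wick{X_{k_1}X_{k_2}}e_{k_1+k_2}Y_{i,n'}]$. By Wick's theorem and \eqref{eq:Z} there are two pairings. They contribute equally, because $m_{\eps,k}$ is symmetric in $k_1,k_2$. This gives \eqref{eq:dual}.

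The next lemma is proved in Appendix~\ref{s:app}.

\begin{lemma}\label{lem:sto}
Let $I\subset\R$ be a bounded interval. For all $i,j\geq0$, $n\in\Gamma_j$ and $n'\in\Gamma_i$,
\begin{gather}
\|Y_{j,n}\|_{L^\infty(I\times\T^d)}\lesssim N_j^{2-d+\eta},\qquad\|\partial_tY_{j,n}\|_{L^2(I;H^{-s})}\lesssim N_j^{4-3d/2+\eta},\label{eq:Y}\\
\|T_{j,n}\|_{s,I}\lesssim N_j^{d-4+\eta},\qquad\|W_{j,n}\|_{L^2(I;H^{-s})}\lesssim N_j^{a+\eta},\label{eq:TW}\\
\big\|W_{j,n}Y_{i,n'}-\E[W_{j,n}Y_{i,n'}]\big\|_{L^2(I;H^{-s})}\lesssim N_j^{a+\eta}N_i^{2-d+\eta}.\label{eq:WY}
\end{gather}
The implicit constant is a random variable with finite moments of all orders.
\end{lemma}

\subsection{Decomposition of the nonlinearity}

We call $w$ \emph{admissible} if it is given together with a representation
\begin{equation}\label{eq:adm}
w=f+\sum_{i\geq j_0}\sum_{n\in\Lambda_i}A_{i,n}Y_{i,n},\qquad\sum_{n\in\Lambda_i}\tn{A_{i,n}}\lesssim N_i^{d-2-\gamma_d+8s\eta}.
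\end{equation}
All amplitudes with $i<j_0$ or $n\notin\Lambda_i$ are understood to be zero. The frequencies of $Y_{i,n}$ are $O(N_i)$. By Bernstein's inequality, \eqref{eq:Y} and \eqref{eq:par},
\begin{equation}\label{eq:reg}
\Big\|\sum_nA_{i,n}Y_{i,n}\Big\|_{C(\overline I;\cX^\gamma)}\lesssim N_i^{\gamma-\gamma_d+9s\eta}\leq N_i^{-\eta}.
\end{equation}
For admissible $w$ we define the product with the expectations removed,
\[
W_{j,n}\odot w=W_{j,n}f+\sum_{i,n'}A_{i,n'}\big(W_{j,n}Y_{i,n'}-\E[W_{j,n}Y_{i,n'}]\big),
\]
and we put
\[
F_{j,n}(w)=3W_{j,n}\odot w+3XB_{j,n}(w,w)+9\beta_{j,n}(X+w).
\]

\begin{lemma}\label{lem:dec}
Almost surely, the following holds for every admissible $w$ and $u=X+w$. First,
\begin{equation}\label{eq:F}
\|F_{j,n}(w)\|_{s,I}\lesssim N_j^{a+\eta},
\end{equation}
where the constant depends on the amplitudes only through the constant in \eqref{eq:adm}. Second, for every mollifier,
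\begin{equation}\label{eq:dec}
u_\eps^3-C_\eps u_\eps=w^3+\sum_{j\geq0}\sum_{n\in\Gamma_j}\mu_{j,n}(\eps)\big(T_{j,n}+F_{j,n}(w)+A_{j,n}\big)+o(1)
\end{equation}
in $H^{-K}_\loc$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:TW} and \eqref{eq:WY},
\[
\|W_{j,n}\odot w\|_{L^2(I;H^{-s})}\lesssim N_j^{a+\eta}\Big(1+\sum_iN_i^{-\gamma_d+9s\eta}\Big)\lesssim N_j^{a+\eta}.
\]
If $g$ has frequencies $O(N_j)$, then for $t\in I$
\[
|\la X(t)g,\varphi\ra|\lesssim\|g\varphi\|_{B^{\sigma+\eta}_{1,1}}\lesssim N_j^{\sigma+\eta}\|g\|_{L^1}\|\varphi\|_{H^s}.
\]
For $j\geq1$, the shell $\bS_j$ is the disjoint union of two product sets. On the first $|k_1|_\infty\geq N_j$, and on the second $|k_2|_\infty\geq N_j$. The function $\psi_{j,n}$ is a product of unimodular functions of $k_1$ and of $k_2$. So $B_{j,n}(w,w')$ is a sum of two products of Fourier multipliers of $w$ and $w'$, and the Cauchy--Schwarz inequality gives
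\begin{equation}\label{eq:XB}
\|XB_{j,n}(w,w')\|_{H^{-s}}\lesssim N_j^{\sigma+\eta}\big(\|w^{\geq j}\|_{L^2}\|w'\|_{L^2}+\|w\|_{L^2}\|w'^{\geq j}\|_{L^2}\big).
\end{equation}
Here $w^{\geq j}$ is the part of $w$ with $|k|_\infty\geq N_j$ if $j\geq 1$, and $w^{\geq0}=w$. Since $\gamma>\gamma_d/2=\sigma-a$, we have $\|w^{\geq j}\|_{L^2}\lesssim N_j^{a-\sigma}$. The last term of $F_{j,n}(w)$ is bounded. This proves \eqref{eq:F}.

Next, we take the $k$-th Fourier coefficient of the first three terms in \eqref{eq:expand}, split the sum over $\kappa$ into shells, and insert \eqref{eq:inv}. This gives
\[
\wick{X_\eps^3}+3\wick{X_\eps^2}w_\eps+3X_\eps w_\eps^2=\sum_{j,n}\mu_{j,n}(\eps)\big(T_{j,n}+3W_{j,n}w+3XB_{j,n}(w,w)\big).
\]
For $\eps>0$ all series converge absolutely by \eqref{eq:mu}. By \eqref{eq:dual},
\[
3\sum_{j,n}\mu_{j,n}(\eps)\big(W_{j,n}w-W_{j,n}\odot w\big)=\sum_{i,n'}\mu_{i,n'}(\eps)A_{i,n'} .
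\]
Finally, $b_\eps u_\eps-\sum_{j,n}\mu_{j,n}(\eps)\beta_{j,n}u$ is obtained from $u$ by the multiplier with symbol
\[
\sum_\kappa\beta(\kappa)\big(m_{\eps,0}(\kappa)\hat\rho(\eps k)-m_{\eps,k}(\kappa)\big).
\]
Its absolute value is at most $C\eps|k|\sum_\kappa\beta(\kappa)|\hat\rho(\eps k_1)\hat\rho(\eps k_2)|\lesssim\eps|k|\log(2/\eps)$. So this difference tends to zero. Since $w_\eps^3\to w^3$ locally uniformly, \eqref{eq:dec} follows.
\end{proof}

\subsection{Construction of $v^1$, $v^2$ and of the errors}

Formula \eqref{eq:dec} tells us how to choose the amplitudes. We first define, for all $j\geq j_0$ and $n\in\Lambda_j$ at once,
\[
A^1_{j,n}=-\cC_{M_j,\,N_j^{d-4+4s\eta}}\,T_{j,n},\qquad v^1=\sum_{j\geq j_0}\sum_{n\in\Lambda_j}A^1_{j,n}Y_{j,n},\qquad w_{j_0}=f+v^1 .
\]

We then proceed by induction on $j\geq j_0$. Suppose that $w_j$ and the amplitudes $A^2_{i,n}$ with $i<j$ are known. For admissible $w'$ and $i<j$ put
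\[
H_{i,n}(w')=T_{i,n}+F_{i,n}(w')+A^1_{i,n}+A^2_{i,n}.
\]
The error at level $j$ is
\[
R_j=-\cL w_j-w_j^3-\sum_{0\leq i<j}\sum_{n\in\Gamma_i}\mu_{i,n}(0)H_{i,n}(w_j).
\]
Now \eqref{eq:PD} defines $D_j$. For $n\in\Lambda_j$ we set
\[
A^2_{j,n}=-\cC_{M_j,\,N_j^{a+4s\eta}}\,F_{j,n}(w_j),
\]
and we complete the step by
\[
v_j^2=\lambda_j^{-1}D_jY_{j,0}+\sum_{n\in\Lambda_j}A^2_{j,n}Y_{j,n},\qquad w_{j+1}=w_j+v_j^2 .
\]
Finally let $v^2=\sum_{j\geq j_0}v_j^2$, $v=v^1+v^2$ and $w=f+v$. The amplitudes of $w$ are
\[
A_{j,n}=A^1_{j,n}+A^2_{j,n}+\mathbf 1_{n=0}\,\lambda_j^{-1}D_j .
\]
By Lemma~\ref{lem:smooth}(a), \eqref{eq:D} and $|\Lambda_j|\lesssim N_j^{2s\eta}$,
\begin{equation}\label{eq:A}
\sum_n\tn{A^1_{j,n}}\lesssim N_j^{d-4+8s\eta},\qquad\tn{D_j}+\sum_n\tn{A^2_{j,n}}\lesssim N_j^{a+8s\eta}.
\end{equation}
Both $d-4$ and $a$ are at most $d-2-\gamma_d$. So $w$ and all $w_j$ are admissible with one deterministic constant. In particular, each step of the induction is well defined.

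\subsection{Verification of (i) and (ii)}

The regularity and the moment bound in (i) follow from \eqref{eq:reg}. The constant there is a deterministic multiple of the one in Lemma~\ref{lem:sto}, whose law depends only on the length of $I$. By \eqref{eq:Y} and \eqref{eq:adm},
\[
\Big\|\partial_t\sum_nA_{j,n}Y_{j,n}\Big\|_{L^2(I;H^{-s})}\lesssim N_j^{-\gamma_d+9s\eta}+N_j^{2-d/2-\gamma_d+9s\eta}\lesssim N_j^{-1/4}.
\]
Hence $\la v,\varphi\ra$ is absolutely continuous, and its quadratic variation vanishes. All operations in the construction use only the past and, for $J=\R$, commute with translations. This gives (ii).

\subsection{Verification of (iii) and (iv)}

We first show that later perturbations hardly affect earlier shells:
\begin{equation}\label{eq:stab}
\|F_{i,n}(w)-F_{i,n}(w_j)\|_{s,I}\lesssim N_j^{-1/4},\qquad i\leq j,\quad j\geq j_0,\quad n\in\Gamma_i .
\end{equation}
We have $w-w_j=\sum_{l\geq j}v_l^2$. By \eqref{eq:Y} and \eqref{eq:A}, this function is $O(N_j^{-\nu+9s\eta})$ on $I\times\T^d$. By \eqref{eq:WY} and \eqref{eq:A}, the term $W_{i,n}\odot w$ changes by $O(N_i^{a+\eta}N_j^{-\nu+9s\eta})$. By \eqref{eq:XB}, the other two terms change by $O(N_i^{\sigma+\eta}N_j^{-\nu+9s\eta})$. Now \eqref{eq:stab} follows from \eqref{eq:exp} and \eqref{eq:par}.

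Next, put $E_j(\eps)=\sum_{n\in\Gamma_j}\mu_{j,n}(\eps)H_{j,n}(w)$. We claim that
\begin{equation}\label{eq:E}
\sup_{\eps\in[0,1]}\|E_j(\eps)\|_{K,I'}\lesssim N_j^{-1/4}.
\end{equation}
Only large $j$ need to be considered. By \eqref{eq:TW}, \eqref{eq:F} and Lemma~\ref{lem:smooth}(b), the clipping in $A^1_{j,n}$ and $A^2_{j,n}$ then has no effect on $I'$. So for $n\in\Lambda_j$ we have, on $I'$,
\[
H_{j,n}(w)=(1-\cS_{M_j}^2)\big(T_{j,n}+F_{j,n}(w_j)\big)+F_{j,n}(w)-F_{j,n}(w_j).
\]
Lemma~\ref{lem:smooth}(c), \eqref{eq:stab} and \eqref{eq:par} give
\[
\|H_{j,n}(w)\|_{K,I'}\lesssim M_j^{s-K}N_j^d+N_j^{-1/4}\lesssim N_j^{-1/4}.
\]
For $n\notin\Lambda_j$ we only use $\|H_{j,n}(w)\|_{K,I'}\lesssim N_j^d$. By \eqref{eq:mu},
\[
\sum_{n\in\Gamma_j}\|\mu_{j,n}(\eps)\|\lesssim1,\qquad\sum_{n\notin\Lambda_j}\|\mu_{j,n}(\eps)\|\lesssim N_j^{-d-1}.
\]
This proves \eqref{eq:E}.

We can now define
\[
R=-\cL w-w^3-\sum_{j\geq0}E_j(0).
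\]
By \eqref{eq:stab}, the double sum in $R_j$ differs from $\sum_{i<j}E_i(0)$ by $O(jN_j^{-1/4})$. Also $w_j\to w$ locally uniformly. Thus $R_j\to R$ in $H^{-K}_\loc$, which is (iii).

Finally, \eqref{eq:dec} reads
\[
u_\eps^3-C_\eps u_\eps=w^3+\sum_{j\geq0}E_j(\eps)+\sum_{j\geq j_0}r_j(\eps)D_j+o(1).
\]
Each $E_j(\eps)$ tends to $E_j(0)$ as $\eps\to0$. By \eqref{eq:E} and dominated convergence, (iv) follows. \qed

\begin{remark}
For $d\geq3$ the proof shows that \eqref{eq:weak} holds almost surely, outside a null set which does not depend on the mollifier.
\end{remark}

\section{Optimality -- proof of Theorem \ref{thm:sharp}}\label{s:sharp}

\subsection{The case $d=2$}

Let $X+w$ and $X+w'$ be two solutions as in the statement. By \eqref{eq:expand} and Lemma~\ref{lem:conv2}, the difference $z=w-w'$ satisfies $z(0)=0$ and
\[
\cL z=-3\wick{X^2}z-3X(w+w')z-(w^2+ww'+w'^2)z .
\]
By Lemma~\ref{lem:prod} and \eqref{eq:wick2}, the $H^{-1/4}$ norm of the right hand side is at most $h(t)\|z(t)\|_{\cX^\gamma}$, where $h\in L^8_\loc([0,\infty))$ almost surely. Since $H^{5/4}\subset\cX^\gamma$, Duhamel's formula gives
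\[
\|z(t)\|_{\cX^\gamma}\lesssim\int_0^t(t-t')^{-3/4}h(t')\|z(t')\|_{\cX^\gamma}\,dt'.
\]
By H\"older's inequality, $\|z(t)\|_{\cX^\gamma}^{16}\lesssim\int_0^t\|z(t')\|^{16}_{\cX^\gamma}dt'$ on bounded intervals. Gronwall's lemma gives $z=0$.

\subsection{The case $d=3$}

Suppose that $u=X+w$ is a weak solution with $w\in C(I;\cX^\gamma)$. Fix $\alpha\in(1,\gamma)$ and $\varphi\in C_c^\infty(I\times\T^3)$. The $k$-th Fourier coefficient of $\wick{X_\eps^2}(t)$ has variance $O(\la k\ra^{-1})$. So $X_\eps$ and $\wick{X_\eps^2}$ are bounded in $L^2(\Omega\times I;H^{-\alpha})$. Almost surely, $w_\eps\varphi$ and $w_\eps^2\varphi$ are bounded in $L^2(I;H^\alpha)$. Moreover, $\la\wick{X_\eps^3},\varphi\ra$ is bounded in $L^2(\Omega)$, as one sees by summing \eqref{eq:Tvar} over the shells.

Thus the first four terms in \eqref{eq:expand}, tested against $\varphi$, are bounded in probability. By \eqref{eq:weak}, so is $b_\eps\la u_\eps,\varphi\ra$. As $b_\eps\to\infty$, we get $u=0$ on $I$. This is impossible, because $X(t)$ is not a function.

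\subsection{The case $d\geq4$}

Suppose again that $u=X+w$ is a weak solution with $w\in C(I;\cX^\gamma)$. Fix $2<\alpha<\min(\gamma,5/2)$ and a non-zero $\zeta\in C_c^\infty(I)$ with $\zeta\geq0$. Put $h_\eps=|\log\eps|^{1/2}$ if $d=4$, and $h_\eps=\eps^{4-d}$ if $d\geq5$. For small $\eps$,
\begin{align*}
\E\la\wick{X_\eps^3},\zeta\ra^2&=6\sum_\kappa|m_{\eps,0}(\kappa)|^2q_{k_1}q_{k_2}q_{k_1+k_2}\iint\zeta(t)\zeta(t')e^{-(\la k_1\ra^2+\la k_2\ra^2+\la k_1+k_2\ra^2)|t-t'|}dt\,dt'\\
&\gtrsim\sum_{|\kappa|\leq c/\eps}\la\kappa\ra^{-8}\gtrsim h_\eps^2 .
\end{align*}
Since $h_\eps^{-1}\la\wick{X_\eps^3},\zeta\ra$ lies in the third chaos, it does not tend to zero in probability. We show that the other terms in \eqref{eq:expand}, tested against $\zeta$, are $o(h_\eps)$ in probability. As $h_\eps\to\infty$, this contradicts \eqref{eq:weak}.

The term $w_\eps^3$ is bounded. The term $X_\eps w_\eps^2$ is $o(h_\eps)$, because $\E\|X_\eps(t)\|_{H^{-2}}^2\lesssim1+\eps^{5-d}=o(h_\eps^2)$.

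For the remaining term, the Cauchy--Schwarz inequality shows that the $l$-th Fourier coefficient of $\wick{X_\eps^2}(t)$ has variance at most $C\la\eps l\ra^{-d}\sum_kq_k^2|\hat\rho(\eps k)|^2$. For $d\geq5$ this gives
\[
\E\|\wick{X_\eps^2}(t)\|_{H^{-\alpha}}^2\lesssim\eps^{2\alpha-d}\eps^{4-d}=o(h_\eps^2),
\]
which suffices.

For $d=4$ it shows that $h_\eps^{-1}\wick{X_\eps^2}$ is bounded in $L^2(\Omega\times I;H^{-\alpha})$. Tested against $\zeta'(t)e_l(x)$, with any deterministic $\zeta'\in L^2(I)$, it has variance $O(h_\eps^{-2}\sum_kq_k^3)$, which tends to zero. On the other hand, $\zeta w_\eps\to\zeta w$ in $L^2(I;H^\alpha)$ almost surely. We approximate $\zeta w$ by its projections onto finitely many of these test functions. It follows that $h_\eps^{-1}\la\wick{X_\eps^2}w_\eps,\zeta\ra\to0$ in probability. \qed

\appendix
\section{Estimates for the stochastic objects}\label{s:app}

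We prove Lemma~\ref{lem:sto}. It is enough to bound each norm in $L^p(\Omega)$, for all large $p$, by the stated power with $\eta$ replaced by $\eta/2$. Indeed, $|\Gamma_j|=(8N_j)^{2d}$, so the $p$-th moments of the normalized quantities are then summable over all indices. For the Hilbert norms it suffices to take $p=2$, by hypercontractivity.

We use repeatedly that, for $d\geq3$ and uniformly in $l$,
\begin{equation}\label{eq:sumq}
\sum_{|k|\lesssim N}q_{l-k}\lesssim N^{d-2},
\end{equation}
and that $\min(q_{k_1},q_{k_2})\lesssim N_j^{-2}$ on $\bS_j$.

\emph{The blocks.} By \eqref{eq:wick} and \eqref{eq:Z},
\[
\E|Y_{j,n}(t,x)|^2\lesssim N_j^{-4d}N_j^{2d}N_j^4=N_j^{4-2d}.
\]
The same bound holds for $N_j^{-1}\nabla Y_{j,n}$ and $N_j^{-2}\partial_tY_{j,n}$. We apply hypercontractivity and Sobolev's embedding on boxes with sides $N_j^{-2}$ in time and $N_j^{-1}$ in space. This bounds the supremum of $|Y_{j,n}|$ in $L^p(\Omega)$ by $CN_j^{2-d+(d+2)/p}$.

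A single Fourier coefficient of $\partial_tY_{j,n}$ involves only $O(N_j^d)$ pairs $\kappa$. Its variance is therefore $O(N_j^{-4d}N_j^dN_j^8)$. This proves \eqref{eq:Y}.

\emph{The cubic objects.} Let $\zeta\in L^2(I)$. For $\kappa\in\bS_j$, the correlations of $\wick{X_{k_1}X_{k_2}X_{k_3}}$ decay in time at a rate at least $N_j^2$. Hence, by \eqref{eq:sumq},
\begin{equation}\label{eq:Tvar}
\E\Big|\int\zeta(t)\hat T_{j,n}(t,k)\,dt\Big|^2\lesssim\frac{\|\zeta\|_{L^2}^2}{N_j^2}\sum_{\kappa\in\bS_j}q_{k_1}q_{k_2}q_{k-k_1-k_2}\lesssim\|\zeta\|_{L^2}^2N_j^{2d-8},
\end{equation}
uniformly in $k$. The embedding of $L^2(I\times\T^d)$ into $H^{-s}(I;H^{-s})$ is Hilbert--Schmidt. This gives the first bound in \eqref{eq:TW}.

\emph{The quadratic objects.} Uniformly in $l$,
\begin{equation}\label{eq:Wvar}
\sum_{\kappa\in\bS_j,\;k_1+k_2=l}q_{k_1}q_{k_2}\lesssim N_j^{d-4}\leq N_j^{2a}.
\end{equation}
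With \eqref{eq:wick}, this gives the second bound in \eqref{eq:TW}.

\emph{The products.} Consider the $k$-th Fourier coefficient of $W_{j,n}Y_{i,n'}-\E[W_{j,n}Y_{i,n'}]$ at a fixed time. It has components in the fourth and in the second chaos.

The first of them is a sum of terms $\wick{X_{k_1}X_{k_2}Z^i_{l_1}Z^i_{l_2}}$ with $k_1+k_2=k+l_1+l_2$ and coefficients $O(N_i^{-2d})$. We apply \eqref{eq:wick} and sum over $(k_1,k_2)$ first, using \eqref{eq:Wvar}. The variance is $O(N_j^{2a}N_i^{4-2d})$.

The second arises from one contraction. Let $N=\min(N_i,N_j)$. The contracted frequency takes $O(N^d)$ values, each with weight one by \eqref{eq:Z}. So this component is a sum of terms $\wick{X_{k+l}Z^i_l}$ with coefficients $O(N^dN_i^{-2d})$. Since $|l|\lesssim N_i$ and $|k+l|\lesssim N_j$, there are $O(N^d)$ values of $l$. Moreover $q_{k+l}\la l\ra^2\lesssim\la k\ra^2$. By \eqref{eq:wick}, the variance is at most a constant times
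\[
\la k\ra^2N^{3d}N_i^{-4d}\leq\la k\ra^2N^{d-4}N_i^{4-2d}\leq\la k\ra^2N_j^{2a}N_i^{4-2d}.
\]
As $\sum_k\la k\ra^{2-2s}<\infty$, this proves \eqref{eq:WY}. \qed

\begin{thebibliography}{HZZ23b}

\bibitem[Aiz82]{Aiz82} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, \emph{Comm. Math. Phys.} 86 (1982).

\bibitem[ADC21]{ADC21} M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, \emph{Ann. of Math.} 194 (2021).

\bibitem[BV19]{BV19} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).

\bibitem[CC18]{CC18} R. Catellier, K. Chouk, Paracontrolled distributions and the 3-dimensional stochastic quantization equation, \emph{Ann. Probab.} 46 (2018).

\bibitem[CF18]{CF18} K. Chouk, P. K. Friz, Support theorem for a singular SPDE: the case of gPAM, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

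\bibitem[Chr05]{Chr05} M. Christ, Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation, preprint, 2005.

\bibitem[DD03]{DD03} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003).

\bibitem[DS09]{DS09} C. De Lellis, L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009).

\bibitem[DY26]{DY26} H. Dong, K. Yamazaki, Remarks on the convex integration technique applied to singular stochastic partial differential equations, arXiv:2601.09990.

\bibitem[Fr\"o82]{Fro82} J. Fr\"ohlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions, \emph{Nuclear Phys. B} 200 (1982).

\bibitem[GH21]{GH21} M. Gubinelli, M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021).

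\bibitem[GIP15]{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, \emph{Forum Math. Pi} 3 (2015).

\bibitem[Hai14]{Hai14} M. Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014).

\bibitem[HS22]{HS22} M. Hairer, P. Sch\"onbauer, The support of singular stochastic partial differential equations, \emph{Forum Math. Pi} 10 (2022).

\bibitem[HZZ23a]{HZZ23a} M. Hofmanov\'a, R. Zhu, X. Zhu, Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem[HZZ23b]{HZZ23b} M. Hofmanov\'a, R. Zhu, X. Zhu, A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity, \emph{J. Funct. Anal.} 285 (2023); arXiv:2205.13378.

\bibitem[Jan97]{Jan97} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

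\bibitem[LZ23]{LZ23} H. L\"u, X. Zhu, Sharp non-uniqueness of solutions to 2D Navier--Stokes equations with space-time white noise, arXiv:2304.06526.

\bibitem[MW17]{MW17} J.-C. Mourrat, H. Weber, The dynamic $\Phi^4_3$ model comes down from infinity, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[PW81]{PW81} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, \emph{Sci. Sinica} 24 (1981).

\bibitem[Pat26]{Pat26} M. Pathak, Nontrivial weak solutions of the stationary KdV equation in sharp $L^p$ spaces, arXiv:2603.12555.

\bibitem[TW18]{TW18} P. Tsatsoulis, H. Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem[Yam25]{Yam25} K. Yamazaki, Recent developments on convex integration technique applied to stochastic partial differential equations, 2025.

\end{thebibliography}

\end{document}
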